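\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definition}[lemma]{Definition}
\newenvironment{Proof}{\noindent{\bf Proof:} }{\hfill$\Box$\medskip}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cP}{\mathcal P}
\newcommand{\Prob}{{\rm Prob}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\title{Local models and residual selection\\ for optimal private query release}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Private query release consists in publishing approximate answers to a given family of linear queries on a database of at most $n$ records of $N$ possible types, under $(\e,\delta)$-differential privacy. Adding data-independent noise is nearly optimal when $n$ is large, but it cannot take advantage of a small $n$. In that regime the optimal error of an arbitrary family has been characterized for the mean square norm. The same problem for the worst case error over the queries was left open in the work of Nikolov, Talwar and Zhang and in the survey of Vadhan. In this paper we solve it for every norm. The optimal error is $\e^{-1}$ times the hereditary partial discrepancy of sets of at most $\e n$ types, up to a factor $O(\log^2(2\e n)\log(2N))$, and the upper bound holds with $\delta=0$. For $\delta=0$ we also show that the packing lower bound is tight up to $O(\log^2(2\e n))$, independently of $N$ and of the number of queries. Our approach parallels an idea of Cohen, Dahmen, Mula and Nichols from state estimation: a global linear method is replaced by a finite family of local models, one of which is selected through a residual. We construct a family for which the price of private selection does not depend on the number of models. As an application, halfspace counting in $\R^d$ has private error $n^{1/2-1/(2d)}$ for fixed $\e$, up to a power of $\log N$.
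\end{abstract}

\section{Introduction}

\subsection{Linear queries and differential privacy}

Many statistics of a population are sums of individual contributions. If each record has one of $N$ types, a database is described by its histogram $y=(y_1,\dots,y_N)$, and such a statistic has the form
\be
u(y)=\sum_{i=1}^N y_ia_i,
\ee
where $a_1,\dots,a_N$ are known vectors of a finite dimensional normed space $(V,\|\cdot\|)$. The main example is a family of $m$ {\it counting queries}. Then $a_i\in\{0,1\}^m$ lists the queries satisfied by type $i$, and $V=\R^m$ carries the $\ell^\infty$ norm. We write $|\cdot|$ for the $\ell^1$ norm on $\R^N$, and for real $t\geq 0$ we set
\be
B_t:=\{h\in\Z^N: |h|\leq t\},\qquad Y_t:=\{y\in B_t: y\geq 0\},\qquad a_*:=\max_i\|a_i\|.
\ee
The set of databases is $Y:=Y_n$, for an integer $n\geq1$. Any $y,y'\in Y$ are joined inside $Y$ by a path of $|y-y'|$ unit steps, obtained by first removing and then adding records.

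A {\it mechanism} assigns to each $y\in Y$ a random element $u^*(y)$ of $V$. It is {\it $(\e,\delta)$-private} \cite{DKMMN,DMNS} if
\be
\Prob\{u^*(y)\in O\}\leq e^{\e}\,\Prob\{u^*(y')\in O\}+\delta
\label{dp}
\ee
for all Borel sets $O$ and all $y,y'\in Y$ with $|y-y'|=1$. One speaks of {\it pure} privacy if $\delta=0$ and of {\it approximate} privacy otherwise. We are interested in the optimal error
\be
E_{\e,\delta}:=\inf\Big\{\max_{y\in Y}\E\|u(y)-u^*(y)\| \;:\; u^* \mbox{ is $(\e,\delta)$-private}\Big\}
\ee
for {\it given} vectors $a_i$ and a {\it given} size $n$. Our standing assumptions and notation are
\be
0<\e\leq 1,\qquad 0\leq\delta\leq \frac{\e}{50},\qquad k:=\lfloor \e n\rfloor\geq 1,
\qquad L:=2+\log_2(\e n),\qquad \lambda:=\ln(2N+1).
\ee
The letter $C$ denotes absolute constants, unless a subscript indicates otherwise.

\subsection{Earlier mechanisms: additive noise, projections and nets}

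The simplest mechanisms have the form $u^*(y)=u(y)+\xi$, where the law of $\xi$ is adapted to the $a_i$ but does not depend on $y$. For databases of unrestricted size they are well understood. Hardt and Talwar \cite{HT} compared them with packing lower bounds for pure privacy and the Euclidean norm, see also \cite{BDKT}. Muthukrishnan and Nikolov \cite{MN} derived lower bounds from hereditary discrepancy. Nikolov, Talwar and Zhang \cite{NTZ} proved that correlated Gaussian noise matches these bounds up to logarithmic factors, in both the $\ell^2$ and $\ell^\infty$ norms. We refer to \cite{ENU} for sharper results when $n$ is large.

Additive noise has an intrinsic limitation. If it is private on $Y_1$, then by translation it is private on every $Y_n$, with the same error. It is therefore subject to the lower bounds that hold for arbitrarily large databases. In practice $N$ is often exponential in the number of attributes, and nonlinear mechanisms do much better when $n\ll N$. Three approaches are relevant here:
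\begin{itemize}
\item Additive noise can be followed by a Euclidean projection. This is optimal up to polylogarithmic factors for all $a_i$ and all $n$, provided that the error is measured in the $\ell^2$ norm \cite{N,NTZ}.
\item Private multiplicative weights \cite{HR} answer counting queries with $\ell^\infty$ error $\sqrt{n/\e}$, up to logarithmic factors, when $\delta>0$. The analogous rate for $\delta=0$ was conjectured in \cite{NU}, and a proof has been announced in \cite{F}. This rate is dictated by the hardest families of queries and does not adapt to a given one.
\item The set $u(Y)$ can be covered by $K$ balls of radius $\alpha$, one of which is chosen by the exponential mechanism \cite{BLR,MT}. The resulting error is of order
\be
\alpha+\frac{a_*}{\e}\ln(2K).
\label{net}
\ee
This approach and its refinements by chaining determine the required number of records up to factors that are polynomial in the inverse relative accuracy, see \cite{BBNS} and \cite[\S5]{V}. They thus leave a gap in $E_{\e,\delta}$ that can be a power of $n$.
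\end{itemize}
The problem of characterizing the optimal $\ell^\infty$ error for arbitrary queries and arbitrary $n$ is left open in \cite{N,NTZ}, and it is stated as an open problem in \cite[\S5]{V}. To our knowledge, no characterization within polylogarithmic factors has been obtained, for either pure or approximate privacy.

\subsection{Objective and outline}

Our objective is to characterize $E_{\e,\delta}$ in every norm. Our approach resembles an idea of Cohen, Dahmen, Mula and Nichols \cite{CDMN} for the recovery of solutions to parametrized PDEs, where linear methods are limited by the Kolmogorov width. These authors split the parameter domain so as to obtain a family of local models with jointly controlled accuracy and stability. Each model proposes an estimator, and a residual decides between them. The outcome meets a benchmark that depends only on the problem.

In our setting, $Y$ plays the role of the parameter domain. Our local estimators are simply constants, and the difficulty lies in the selection. It has to be randomized, which produces the term $\ln(2K)$ in \eqref{net}. We remove this term by using overlapping weighted models, for which the total weight near a set grows slowly with the distance to that set.

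In \S2, we define a discrepancy benchmark $D(k)$ and a packing benchmark $\Delta$, and recall why they give lower bounds.

In \S3, we construct the family of models and analyze the selection. The construction in \S3.2 is the main new ingredient of the paper.

In \S4, we show that the resulting mechanism meets both benchmarks:
\be
\frac{D(k)}{32\,\e}\leq E_{\e,\delta}\leq E_{\e,0}\leq CL^2\lambda\,\frac{D(k)}{\e},
\qquad\mbox{and}\qquad \frac{\Delta}{7}\leq E_{\e,0}\leq CL^2\Delta\quad\mbox{if }\e\leq\frac18 .
\ee
Neither the dimension of $V$ nor its norm affects these factors.

In \S5, we apply the results to halfspace counting and show that logarithmic factors cannot be avoided altogether. Our results concern the achievable error. We do not claim that the mechanism or the benchmarks can be computed in polynomial time.

\section{Optimal release benchmarks}

The two lower bounds of this section are known in substance. We prove them in the form and with the constants that are used later.

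\subsection{A benchmark for approximate privacy}

A {\it partial coloring} of a set $S\subset\{1,\dots,N\}$ is a vector $\sigma\in\{-1,0,1\}^N$ supported in $S$ such that $|\sigma|\geq \#(S)/8$.

\begin{definition}
For real $s\geq0$, the hereditary partial discrepancy at size $s$ is
\be
D(s):=\max_{\#(S)\leq s}\ \min\{\|u(\sigma)\| : \sigma \mbox{ is a partial coloring of } S\}.
\ee
\end{definition}

The function $D$ is non-decreasing, it vanishes for $s<1$, and $D(1)=a_*$. Splitting $S$ into $\lceil \#(S)/k\rceil$ blocks of size at most $k$ and coloring each block gives
\be
D(s)\leq \Big(1+\frac sk\Big)D(k),\qquad s\geq 0.
\label{subadd}
\ee
Iterating partial colorings shows that $D(k)$ differs by a factor at most $C\ln(2k)$ from the same quantity defined with full colorings $\sigma\in\{-1,1\}^S$.

The following bound is the reconstruction argument of Dinur and Nissim \cite{DN}, in the discrepancy form of \cite{MN,NTZ,V}.

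\begin{prop}
\label{lowerD}
One has $E_{\e,\delta}\geq D(k)/(32\,\e)$.
\end{prop}

\begin{Proof}
Let $S$ be a non-empty set that attains $D(k)$, let $s=\#(S)$, and let $q=\lfloor1/\e\rfloor\geq 1/(2\e)$. Draw $b$ uniformly in $\{0,1\}^S$ and apply a private mechanism to $qb$, which belongs to $Y$ since $qk\leq n$.

Changing one bit of $b$ changes $q$ records. Iterating \eqref{dp} gives the same inequality for such a change, with $(\e,\delta)$ replaced by $(1,e/50)$. If $\pi_i$ is the probability that a given guess of $b_i$ based on $u^*(qb)$ is wrong, it follows that $1-\pi_i\leq e\pi_i+e/50$. Therefore
\be
\pi_i\geq \frac14,\qquad i\in S.
\label{bit}
\ee
Let $\hat b\in\{0,1\}^S$ minimize $\|u^*(qb)-u(q\hat b)\|$, and let $\pi$ be the probability that $\|u^*(qb)-u(qb)\|\geq qD(k)/2$. Outside this event we have $\|u(b-\hat b)\|<D(k)$. Then $b-\hat b$ is not a partial coloring of $S$, so that $|b-\hat b|<s/8$. Hence
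$$
\frac s4\leq \E|b-\hat b|\leq \frac s8+\pi s .
$$
Thus $\pi\geq1/8$, and the average error is at least $qD(k)/16$.
\end{Proof}

\subsection{A benchmark for pure privacy}

\begin{definition}
The packing benchmark $\Delta$ is the largest value of
\be
\min_{i\neq j}\|u(y^i)-u(y^j)\|
\ee
over all integers $1\leq t\leq n$ and all $y^1,\dots,y^M\in Y_t$ with $M>e^{2\e t}$.
\end{definition}

The corresponding lower bound is the packing argument of \cite{HT}.

\begin{prop}
\label{lowerP}
One has $E_{\e,0}\geq\Delta/7$.
\end{prop}

\begin{Proof}
Take a family that attains $\Delta$, and note that $M\geq2$. The open balls $O_i$ of radius $\Delta/2$ around the $u(y^i)$ are disjoint, so $\Prob\{u^*(0)\in O_i\}\leq1/M$ for some $i$. By privacy,
$$
\Prob\{u^*(y^i)\in O_i\}\leq \frac{e^{\e t}}M\leq M^{-1/2}\leq 2^{-1/2}.
$$
The error at $y^i$ is thus at least $(1-2^{-1/2})\Delta/2\geq\Delta/7$.
\end{Proof}

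We need three properties of $\Delta$. The second one is Beck's pigeonhole argument \cite{Beck}.

\begin{lemma}
\label{propDelta}
Assume that $\e\leq1/8$. Then
\begin{itemize}
\item[(i)] for real $0\leq t\leq n$, the set $u(B_t)$ is covered by at most $e^{4\e t}$ closed balls of radius $2\Delta$;
\item[(ii)] $D(n)\leq\Delta$;
\item[(iii)] $a_*/\e\leq 8\Delta$.
\end{itemize}
\end{lemma}

\begin{Proof}
In (i) we may assume that $t$ is a positive integer. A maximal subset of $u(Y_t)$ with mutual distances larger than $\Delta$ has at most $e^{2\e t}$ elements, and the balls of radius $\Delta$ around them cover $u(Y_t)$. The claim follows from $B_t\subset Y_t-Y_t$.

For (ii), let $1\leq s=\#(S)\leq n$. By Hoeffding's inequality, a ball of radius $s/8$ contains a fraction at most $e^{-9s/32}$ of $\{0,1\}^S$. A maximal subset of $\{0,1\}^S\subset Y_s$ with mutual distances at least $s/8$ therefore has at least $e^{9s/32}>e^{2\e s}$ elements. Two of them satisfy $\|u(b-b')\|\leq\Delta$, and $b-b'$ is a partial coloring of $S$.

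For (iii), let $t=\lfloor1/(4\e)\rfloor$, so that $1/(8\e)\leq t\leq n$ and $e^{2\e t}<2$. The empty database and the one made of $t$ records of type $i$ show that $\Delta\geq t\|a_i\|$.
\end{Proof}

\section{Private release by model selection}

\subsection{Weighted families of local models}

We consider a finite non-empty family of non-empty sets $F_\nu\subset Y$, called {\it local models}, with weights $w_\nu>0$. The models may overlap, and may even coincide for different indices. For $G\subset Y$ we define its neighborhood and the weight of the models that meet it,
\be
G^+:=Y\cap(G+B_1),\qquad W(G):=\sum_{\nu\,:\,F_\nu\cap G\neq\emptyset}w_\nu .
\ee
As in \cite{CDMN}, we impose two requirements, one on accuracy and one on stability.

\begin{definition}
The family $(F_\nu,w_\nu)$ is $(\alpha,\eta)$-admissible if
\be
{\rm diam}\, u(F_\nu)\leq\alpha\quad\mbox{for all }\nu,
\label{acc}
\ee
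and
\be
W(G^+)\leq e^{\eta}\,W(G)\quad\mbox{for all } G\subset Y.
\label{stab}
\ee
\end{definition}

We shall need $\eta$ to be of the order of $\e$. A partition of $Y$ into two or more cells cannot achieve this: if $G$ is its lightest cell, then $W(G^+)\geq2W(G)$. This is why overlapping models are used.

\subsection{Constructing admissible families}

We split both the set of databases and the sets of possible changes at each dyadic scale. Let $J:=\lceil\log_2n\rceil$ and
\be
T_j:=B_{2^j},\quad 0\leq j<J,\qquad T_J:=Y .
\ee
In all cases $T_j\subset B_{t_j}$, where $t_j:=\min\{2^j,n\}$. For each $j$, let $\cP_j$ be a partition of $T_j$ into $K_j$ cells such that
\be
{\rm diam}\, u(Q)\leq\alpha_j,\qquad Q\in\cP_j.
\label{cells}
\ee

A local model is a sum of cells, taken at the scales prescribed by a binary counter. Its index is
$$
\nu=(p,Q_0,\dots,Q_J),\qquad p\in\{0,\dots,2^J-1\},\quad Q_j\in\cP_j .
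$$
Writing $p=\sum_{j<J}p_j2^j$ with $p_j\in\{0,1\}$, and $\{x\}$ for the fractional part of $x$, we define
\be
F_\nu:=Y\cap\Big(Q_J+\sum_{j<J,\ p_j=1}Q_j\Big),\qquad w_\nu:=\omega_p:=\prod_{j=0}^JK_j^{-\{p/2^j\}} .
\label{models}
\ee
The cells $Q_j$ with $p_j=0$ are part of the index although they do not affect $F_\nu$. Empty models are discarded, which does not change $W$. The models with $p=0$ are non-empty.

\begin{theorem}
\label{family}
The family \eqref{models} is $(\alpha,\eta)$-admissible with
\be
\alpha=\sum_{j=0}^J\alpha_j,\qquad \eta=\sum_{j=0}^J2^{-j}\ln K_j .
\ee
\end{theorem}

\begin{Proof}
Property \eqref{acc} follows from \eqref{cells} and the linearity of $u$.

To prove \eqref{stab}, let $M_p(G)$ be the number of tuples $(Q_0,\dots,Q_J)$ for which the model with counter $p$ meets $G$. Thus
$$
W(G)=\sum_{p=0}^{2^J-1}\omega_pM_p(G).
$$
Fix $p$, let $p':=p+1$ modulo $2^J$, and let $l\in\{0,\dots,J\}$ be such that $2^l$ is the largest power of two dividing $p+1$. We claim that
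\be
M_p(G^+)\leq K_l\,M_{p'}(G).
\label{count}
\ee
Consider a tuple counted by $M_p(G^+)$. There exist $y\in G$, $h\in B_1$ and $h_j\in Q_j$ such that
$$
y=h_J+\sum_{j<J,\ p_j=1}h_j+h .
$$
Suppose first that $l<J$. Then $p_0=\dots=p_{l-1}=1$ and $p_l=0$. The digits of $p'$ are $0$ below position $l$, $1$ at position $l$, and those of $p$ above it. The vector $h':=h+\sum_{j<l}h_j$ satisfies
$$
|h'|\leq1+\sum_{j<l}2^j=2^l,
$$
so it belongs to a cell $Q_l'\in\cP_l$. After replacing $Q_l$ by $Q_l'$, the model with counter $p'$ contains $y$. If instead $l=J$, then $p'=0$, and the same holds when $Q_J'$ is the cell of $\cP_J$ that contains $y$.

In both cases, a change of the single entry $Q_l$ produces a tuple counted by $M_{p'}(G)$. Each such tuple arises from at most $K_l$ tuples, which proves \eqref{count}.

We next compare the weights. The difference $\{p'/2^j\}-\{p/2^j\}$ equals $2^{-j}-1$ for $j\leq l$, and $2^{-j}$ for $l<j\leq J$. Therefore
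\be
\omega_{p'}=e^{-\eta}K_0\cdots K_l\,\omega_p\geq e^{-\eta}K_l\,\omega_p .
\ee
Together with \eqref{count}, this gives $\omega_pM_p(G^+)\leq e^\eta\omega_{p'}M_{p'}(G)$. Since $p\mapsto p'$ is a permutation, summing over $p$ yields \eqref{stab}.
\end{Proof}

\begin{remark}
The carry operation is borrowed from the logarithmic method for dynamic data structures of Bentley and Saxe \cite{BS}. A cell at scale $j$ is renewed at most once in $2^j$ steps, and the weights spread its cost $\ln K_j$ over these steps. Dyadic decompositions also underlie private counting under continual observation \cite{CSS,DNPR}, where noise is added to partial sums. Here there is no time variable, and the counter is a part of the model to be selected.
\end{remark}

\subsection{Model selection and release bounds}

To each model we attach a fixed estimator $u_\nu\in u(F_\nu)$. Given the database $y$, the {\it residual} of the model is the number of records to be added or removed in order to fit it,
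\be
\cR(y,\nu):=\min_{z\in F_\nu}|y-z| .
\ee
By \eqref{acc}, it controls the error through
\be
\|u(y)-u_\nu\|\leq\alpha+a_*\cR(y,\nu).
\label{apost}
\ee
Exact minimization of the residual would not be private. We instead draw $\nu^*$ according to
\be
\Prob\{\nu^*=\nu\}=\frac{w_\nu\,e^{-\e\cR(y,\nu)/2}}{Z(y)},\qquad Z(y):=\sum_\nu w_\nu\,e^{-\e\cR(y,\nu)/2},
\label{select}
\ee
and release $u^*(y):=u_{\nu^*}$. This is the exponential mechanism of McSherry and Talwar \cite{MT}, with a score of the inverse sensitivity type studied in \cite{AD}.

\begin{theorem}
\label{selection}
Assume that the family is $(\alpha,\eta)$-admissible with $\eta\leq\e/4$. Then $u^*$ is $(\e,0)$-private, and for all $y\in Y$,
\be
\Prob\{\cR(y,\nu^*)\geq s\}\leq e^{-\e s/4},\qquad s=0,1,2,\dots
\label{tail}
\ee
In particular,
\be
\E\|u(y)-u^*(y)\|\leq\alpha+\frac{4a_*}\e .
\label{release}
\ee
\end{theorem}

\begin{Proof}
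Adding or removing a record changes each residual by at most $1$. The numerator and denominator in \eqref{select} thus change by a factor at most $e^{\e/2}$ each, which proves privacy.

For integers $t\geq0$, let $G_t:=\{z\in Y:|y-z|\leq t\}$. Then $W_t:=W(G_t)$ is the total weight of the models with residual at most $t$. The path property of $Y$ gives $G_{t+1}=G_t^+$, and so $W_{t+s}\leq e^{\eta s}W_t$. Let $\theta=e^{-\e/2}$. The identity $\theta^r=(1-\theta)\sum_{t\geq r}\theta^t$ yields
$$
Z(y)=(1-\theta)\sum_{t\geq0}\theta^tW_t,
$$
as well as
$$
\sum_{\nu\,:\,\cR(y,\nu)\geq s}w_\nu\theta^{\cR(y,\nu)}\leq(1-\theta)\sum_{t\geq0}\theta^{t+s}W_{t+s}\leq(\theta e^\eta)^sZ(y).
$$
This proves \eqref{tail}. Summing over $s\geq1$ gives $\E\,\cR(y,\nu^*)\leq4/\e$, and \eqref{release} follows from \eqref{apost}.
\end{Proof}

In contrast to \eqref{net}, the number of models does not appear in \eqref{release}. Combining the two theorems reduces private release to a covering problem.

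\begin{cor}
\label{master}
For any partitions satisfying \eqref{cells},
\be
\sum_{j=0}^J2^{-j}\ln K_j\leq\frac\e4\quad\Longrightarrow\quad E_{\e,0}\leq\sum_{j=0}^J\alpha_j+\frac{4a_*}\e .
\label{budget}
\ee
\end{cor}

\section{Meeting the benchmarks}

\subsection{Compression by partial colorings}

It remains to choose the partitions. We use the classical method of halving by colorings of small discrepancy \cite{LSV,MWW}. At each halving we leave a few coordinates uncolored and store them, which saves a logarithmic factor. For $t\geq0$ and an integer $I\geq0$, define
\be
\rho(t,I):=\sum_{i=0}^{I-1}2^i\sum_{r=0}^{12(I-i)-1}D\big((7/8)^rs_i\big),\qquad s_i:=\min\{N,2^{-i}t\}.
\label{rho}
\ee

\begin{lemma}
\label{compress}
For every $h\in B_t$ there exist $g_0,\dots,g_I\in\Z^N$ such that
\be
|g_i|\leq 2^{i-2I}t,\quad 0\leq i\leq I,\qquad\mbox{and}\qquad\Big\|u(h)-\sum_{i=0}^I2^iu(g_i)\Big\|\leq\rho(t,I).
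\ee
\end{lemma}

\begin{Proof}
Starting from $h_0=h$, we construct $h_i\in\Z^N$ with $|h_i|\leq2^{-i}t$. Given $h_i$ with $i<I$, let $S$ be the set of indices where it is odd, so that $\#(S)\leq s_i$. We apply an optimal partial coloring to $S$, then one to the set of indices that remain uncolored, and so on, for $12(I-i)$ rounds. After $r$ rounds, at most $(7/8)^rs_i$ indices remain. The sum $\sigma_i\in\{-1,0,1\}^N$ of these colorings therefore satisfies
$$
\|u(\sigma_i)\|\leq\sum_{r=0}^{12(I-i)-1}D\big((7/8)^rs_i\big).
$$
Let $g_i$ be the sign of $h_i$ at the indices of $S$ that are still uncolored, and zero elsewhere. Since $(7/8)^{12}\leq1/4$, we have $|g_i|\leq4^{i-I}2^{-i}t=2^{i-2I}t$.

The vector $v:=h_i-g_i$ satisfies $|v|\leq|h_i|$, and it is odd exactly on the support of $\sigma_i$. Hence $v\pm\sigma_i$ have even entries, and $|v+\sigma_i|+|v-\sigma_i|=2|v|$. After changing the sign of $\sigma_i$ if necessary, the integer vector $h_{i+1}:=(v-\sigma_i)/2$ satisfies $|h_{i+1}|\leq|h_i|/2$. By construction,
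$$
h_i=g_i+\sigma_i+2h_{i+1}.
$$
With $g_I:=h_I$, we obtain $h=\sum_{i\leq I}2^ig_i+\sum_{i<I}2^i\sigma_i$, and the result follows.
\end{Proof}

We fix such a tuple $(g_0,\dots,g_I)$ for each $h$. The bounds on the $|g_i|$ add up to at most $2^{1-I}t$. Moreover $\#(B_s)\leq(2N+1)^{\lfloor s\rfloor}\leq e^{\lambda s}$, since an element of $B_s$ is a sum of $\lfloor s\rfloor$ elements of $B_1$. Grouping the vectors that have the same tuple, we obtain for any $j$ and $I$ a partition of $T_j\subset B_{t_j}$ with
\be
2^{-j}\ln K_j\leq2^{1-I}\lambda,\qquad\alpha_j=2\rho(t_j,I).
\label{part}
\ee

\subsection{The optimal error for approximate privacy}

We call a scale $j$ {\it active} if $2^j>1/\e$. Since $2^J<2n$, there are at most $L$ active scales. In the next two theorems we use the trivial partition at the other scales, with $K_j=1$ and $\alpha_j=2^{j+1}a_*$. These $\alpha_j$ add up to at most $4a_*/\e$, so Corollary \ref{master} gives
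\be
2^{-j}\ln K_j\leq\frac{\e}{4L}\ \mbox{ for all active } j\quad\Longrightarrow\quad E_{\e,0}\leq\sum_{j\ {\rm active}}\alpha_j+\frac{8a_*}\e .
\label{active}
\ee
We can now solve the problem described in \S1.2.

\begin{theorem}
\label{mainD}
For any vectors $a_1,\dots,a_N$ and any norm,
\be
\frac{D(k)}{32\,\e}\leq E_{\e,\delta}\leq E_{\e,0}\leq CL^2\lambda\,\frac{D(k)}\e .
\ee
\end{theorem}

\begin{Proof}
In view of Proposition \ref{lowerD}, only the last inequality needs a proof. We insert \eqref{subadd} in \eqref{rho}. Using $\sum_{i<I}2^i(I-i)\leq2^{I+1}$ and $\sum_{r\geq0}(7/8)^r=8$, we find
$$
\rho(t,I)\leq D(k)\Big(24\cdot2^I+\frac8k\sum_{i<I}\min\{2^iN,t\}\Big).
$$
In the last sum, the indices with $2^i\leq t/N$ contribute at most $2t$. There are at most $1+\log_2N$ indices with $t/N<2^i\leq t$, and each contributes $t$. The indices with $2^i>t$ contribute at most $\sum_{i<I}2^i\leq 2^I$. Since $n/k\leq2/\e$, it follows that
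\be
\rho(t,I)\leq D(k)\Big(32\cdot2^I+\frac{16}\e(3+\log_2N)\Big),\qquad t\leq n.
\label{rhoD}
\ee
At the active scales we use the partitions \eqref{part}, with $I$ the smallest integer such that $2^I\geq8L\lambda/\e$. The condition in \eqref{active} then holds, and \eqref{rhoD} gives $\alpha_j\leq CL\lambda D(k)/\e$. We conclude by summing over the active scales and using $a_*=D(1)\leq D(k)$.
\end{Proof}

In particular, $E_{\e,0}\leq CL^2\lambda\,E_{\e,\delta}$. For linear queries, approximate privacy thus gains at most a polylogarithmic factor over pure privacy, whatever the norm and the size of the database.

\begin{remark}
In \cite{V}, databases have exactly $n$ records and neighbors differ by a replacement. Deleting the last coordinate of the histogram maps this setting onto ours, with the $N-1$ vectors $a_i-a_N$ and the known offset $na_N$. A unit step in our sense is a replacement, and a replacement is at most two unit steps. The lower bound therefore applies as it stands to these vectors, and the upper bound applies after halving $\e$ (if $\e n<2$, the constant output $na_N$ suffices). Hence Theorem \ref{mainD} holds in that setting, with $D$ defined from the vectors $a_i-a_N$.
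\end{remark}

\subsection{A dimension-free bound for pure privacy}

The factor $\lambda$ comes from storing the vectors $g_i$ exactly. It disappears if we compare the error with $\Delta$.

\begin{theorem}
\label{mainP}
Assume that $\e\leq1/8$. For any vectors $a_1,\dots,a_N$ and any norm,
\be
\frac\Delta7\leq E_{\e,0}\leq CL^2\Delta .
\ee
\end{theorem}

\begin{Proof}
The lower bound is Proposition \ref{lowerP}. Let $j$ be active, let $t=t_j\leq n$, and let $I$ be the smallest integer such that $2^I\geq32L$. By \eqref{rho} and Lemma \ref{propDelta}(ii),
$$
\rho(t,I)\leq24\cdot2^ID(n)\leq24\cdot2^I\Delta .
$$
For each $i\leq I$, we cover $u(B_{2^{i-2I}t})$ as in Lemma \ref{propDelta}(i), and assign each of its points to one ball that contains it. We place two elements of $T_j$ in the same cell if, for every $i$, their vectors $u(g_i)$ from Lemma \ref{compress} are assigned to the same ball. This partition satisfies
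$$
\ln K_j\leq4\e\sum_{i\leq I}2^{i-2I}t\leq8\e\,2^{j-I}\leq2^j\frac{\e}{4L}.
$$
The image of each cell has diameter at most
$$
2\rho(t,I)+4\Delta\sum_{i\leq I}2^i\leq56\cdot2^I\Delta\leq CL\Delta .
$$
The result follows from \eqref{active} and Lemma \ref{propDelta}(iii).
\end{Proof}

\subsection{Algebraic growth of the discrepancy}

When $D$ is bounded by a power, the largest scales dominate and the factor $L^2$ can be removed.

\begin{theorem}
\label{power}
Assume that $D(s)\leq As^\beta$ for all $s\geq0$, where $0<\beta<1$. Then
\be
E_{\e,0}\leq C_\beta\,A\,n^\beta\Big(\frac\lambda\e\Big)^{1-\beta}.
\ee
\end{theorem}

\begin{Proof}
Summing two geometric series in \eqref{rho} gives $\rho(t,I)\leq C_\beta At^\beta2^{(1-\beta)I}$. At every scale $0\leq j\leq J$ we use the partition \eqref{part}, with $I=I_j$ the smallest integer such that
$$
2^{I_j}\geq16\,(J-j+1)^2\,\frac\lambda\e .
$$
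Then $\sum_j2^{-j}\ln K_j\leq\frac\e8\sum_{r\geq1}r^{-2}\leq\frac\e4$. Since $t_j\leq2^j\leq2^{j-J+1}n$, we also have
$$
\sum_{j=0}^J\alpha_j\leq C_\beta A\,n^\beta\Big(\frac\lambda\e\Big)^{1-\beta}\sum_{r\geq0}2^{-\beta r}(r+1)^2 .
$$
Finally $a_*/\e\leq A/\e\leq An^\beta(\lambda/\e)^{1-\beta}$, because $\e n\geq1$ and $\lambda\geq1$. We conclude by \eqref{budget}.
\end{Proof}

\section{Illustration}

\subsection{Example 1: halfspace counting}

Let the types be $N$ points of $\R^d$, with $d\geq2$. Each query counts the records that lie in a halfspace, and the error is the maximum over all halfspaces. Set
\be
\beta:=\frac12-\frac1{2d}.
\ee
We use two published results. Any $s$ points of $\R^d$ can be given signs $\pm1$ whose sum over each halfspace is at most $C_ds^\beta$ in absolute value \cite{Mat}. Conversely, for any choice of signs on the grid $\{1,\dots,r\}^d$ with $s=r^d$ points, some halfspace has a sum at least $c_ds^\beta$ in absolute value \cite{Al,CMS}.

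The first result gives $D(s)\leq C_ds^\beta$, so Theorem \ref{power} applies. Suppose in addition that the types contain the above grid with $r=\lfloor k^{1/d}\rfloor$, so that $2^{-d}k\leq s\leq k$. We color this grid by $l$ rounds of partial colorings, and then apply the first result to the remaining points. This shows that
$$
c_ds^\beta\leq l\,D(k)+C_d(7/8)^{l\beta}s^\beta .
$$
Taking $l$ large enough in terms of $d$ gives $D(k)\geq c_d'k^\beta$. By Proposition \ref{lowerD} and Theorem \ref{power}, with new constants,
\be
c_d\,n^\beta\e^{\beta-1}\leq E_{\e,\delta}\leq E_{\e,0}\leq C_d\,n^\beta\e^{\beta-1}\lambda^{1-\beta}.
\ee
For halfplanes and fixed $\e$, the optimal error is thus $n^{1/4}$ up to a factor $(\ln N)^{3/4}$. The bounds from \cite{HR,MN,NTZ} give $\min\{n^{1/2},N^{1/4}\}$ for this error, up to logarithmic factors. The improvement is a power of $n$ when $N$ is, for example, of order $n^2$.

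\subsection{Example 2: arbitrary bounded queries}

Let $a_i\in[-1,1]^m$, with the $\ell^\infty$ norm. Independent random signs show that $D(s)\leq\sqrt{2s\ln(2m)}$. Theorem \ref{power} therefore gives
\be
E_{\e,0}\leq C\sqrt{\frac{n\ln(2m)\ln(2N+1)}{\e}} .
\ee
This is the worst case rate for pure privacy discussed in \cite{F,NU}. We claim no priority for it, and include it to show that it is a special case of the present bounds.

\subsection{Example 3: the logarithmic factors}

Let $a_1,\dots,a_N$ be the canonical basis of $\R^N$, so that $u(y)=y$.

For the $\ell^\infty$ norm we have $D(k)=1$. The $N$ databases made of $t$ identical records show that $\Delta\geq t$ whenever $t\leq n$ and $e^{2\e t}<N$. For large $N$ and $\e n\geq\ln N$, Proposition \ref{lowerP} gives $E_{\e,0}\geq c\,\lambda D(k)/\e$. Taking $\e n$ of order $\ln N$, we see that $\lambda$ cannot be replaced by a smaller power of $\lambda$ in Theorem \ref{mainD}.

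Now take $N=k$ and the norm $\|v\|=\sum_{i\leq N}|v_i|/i$. Apply a private mechanism to $qb$, with $q=\lfloor1/\e\rfloor$ and $b$ uniform in $\{0,1\}^N$. We guess $b_i$ by rounding the $i$-th output to $0$ or $q$. By \eqref{bit}, the expected error in each coordinate is at least $q/8$, and therefore
\be
E_{\e,0}\geq\frac{\ln(k+1)}{16\,\e}.
\label{exlow}
\ee
On the other hand, we claim that $\Delta\leq6/\e$. Fix $1\leq t\leq n$, let $\kappa=\e t$, and quantize $y\in Y_t$ by
$$
z_i:=\lfloor y_i/\tau_i\rfloor,\qquad \tau_i:=\frac2\e\sqrt{i/\kappa}.
$$
Then $\sum_i2z_i\sqrt{i/\kappa}\leq\kappa$, so the number of possible vectors $z$ is at most
$$
e^\kappa\prod_{i\geq1}\big(1-e^{-2\sqrt{i/\kappa}}\big)^{-1}\leq\exp\Big(\kappa-\kappa\int_0^\infty\ln\big(1-e^{-2\sqrt x}\big)\,dx\Big)=\exp\Big(\kappa+\frac\kappa2\sum_{r\geq1}r^{-3}\Big)\leq e^{2\e t}.
$$
Among more than $e^{2\e t}$ elements of $Y_t$, two thus have the same $z$. Their distance is at most
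$$
\sum_{i\leq\kappa}\frac{\tau_i}i+\frac{2t}\kappa\leq\frac6\e ,
$$
as claimed. By \eqref{exlow}, this example has $E_{\e,0}\geq c\,L\Delta$. The best possible factor in Theorem \ref{mainP} is therefore between $cL$ and $CL^2$. We do not determine its exact order.

\end{document}
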